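\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\T{\mathbb T}
\def\D{\mathbb D}
\def\E{\mathbb E}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{\bf Random conformal weldings up to and at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the conformal welding problem for the circle homeomorphism defined by critical Gaussian multiplicative chaos. The curve is conformally removable, and one of its two Riemann maps is H\"older continuous. More generally, we weld two disks along two chaos measures with arbitrary parameters in $[0,\sqrt2]$ and an arbitrary joint law. Every rotation of one disk against the other is allowed unless both measures are critical, in which case we exclude a set of rotations of Hausdorff dimension zero.

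This extends theorems of Astala, Jones, Kupiainen and Saksman, of Tecu, and of Kupiainen, McAuley and Saksman.
\end{abstract}

\section{Introduction}

We prove that the welding theorem of Astala, Jones, Kupiainen and Saksman (\cite{AJKS11}) still holds at the critical value of its parameter. They glued a disk carrying arc length to a disk carrying the chaos $e^{\gamma X}dx$, where $X$ is the trace of the Gaussian free field on the circle. They obtained a unique Jordan curve for each $\gamma<\sqrt2$ and asked about $\gamma=\sqrt2$. Tecu (\cite{T12}) let the parameter increase very slowly to $\sqrt2$ along the scales. He obtained a unique curve whose Riemann map has modulus of continuity $\exp(-(\log\frac1t)^{1-2\epsilon})$. Here we weld the critical chaos of \cite{DRSV14} itself, and the corresponding Riemann map turns out to be H\"older.

The same proof welds two random disks by matching their boundary lengths. For independent quantum surfaces with the same parameter this was done by Sheffield (\cite{S16}) in the subcritical case and by Holden and Powell (\cite{HP21}) in the critical case. Uniqueness in the critical case follows from the removability of $SLE_4$, proved by Kavvadias, Miller and Schoug (\cite{KaMS22}). These results rest on exact couplings with $SLE$. Unequal parameters were treated, for independent measures, by Kupiainen, McAuley and Saksman (\cite{KuMS23}) when both are sufficiently small, and by Binder and Kojar (\cite{BK23}) when both are below $0.1818$. We remove the restriction on the parameters and the independence.

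As in \cite{AJKS11}, we surround every point by many loops of controlled modulus. The difficulty comes from arcs that are very short but carry a large mass. The two ends of such an arc are far apart in the length parameter, yet almost touch conformally; we call this a neck. We let our loops cross the seam any bounded number of times, following necks of both disks. The number of crossings is controlled by a count. A system of $r$ arcs has $2r$ ends, and connecting the arcs by necks uses $2r-2$ of them. On average a critical measure supplies at most $r$ such ends, and a subcritical measure strictly fewer. So $r$ stays bounded on average. The probabilistic input concerns one measure at a time, which is why the joint law plays no role.

Several ingredients come from earlier work. Crossing the seam along a tree of good intervals is used in \cite{T12}. Loops with many crossings appear in the work of Lin and Rohde (\cite{LR18}) and in \cite{KaMS22}. Our first moment computation uses the change of measure and the ballot estimate familiar from branching random walks (\cite{AS14}). The removability argument is a variant of that of Jones and Smirnov (\cite{JS00}), close in spirit to a theorem of Ntalampekos (\cite{N24}).

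Section \ref{s:results} states the theorems. Section \ref{s:welding} reduces them to one probabilistic and one deterministic estimate. Section \ref{s:measure} describes the random measure, and Section \ref{s:decoupling} proves the probabilistic estimate. Section \ref{s:explore} constructs the loops, and Section \ref{s:together} completes the proofs.

\section{Results}\label{s:results}

We identify $\T=\mathbb R/\mathbb Z$ with the common boundary of the unit disk $\D$ and its exterior $\D_\infty$. Let $A_k,B_k$ be independent standard Gaussians and put
\[
X^{(n)}(x)=\sum_{k=1}^n\frac{A_k\cos 2\pi kx+B_k\sin2\pi kx}{\sqrt k},\qquad
\nu=\lim_{n\to\infty}\frac{e^{\gamma X^{(n)}(x)}dx}{\int_\T e^{\gamma X^{(n)}}}.
\]
For $0\le\gamma\le\sqrt2$ the limit exists in probability, has no atoms and has full support (\cite{K85}, \cite{DRSV14}, \cite{JuS17}). The parameter of \cite{T12} is $\gamma^2$. Let $h$ be the circle homeomorphism $h(x)=\nu([0,x])$.

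A curve is \emph{conformally removable} if every homeomorphism of the sphere that is conformal off the curve is M\"obius. A welding with a removable curve is unique up to M\"obius maps.

\begin{theorem}\label{t:one}
Let $\gamma=\sqrt2$. Almost surely there are conformal maps $f_+$ of $\D$ and $f_-$ of $\D_\infty$ onto the two sides of a conformally removable Jordan curve such that $h=f_+^{-1}\circ f_-$. For some deterministic $\alpha>0$, the map $f_+$ is $\alpha$-H\"older and $f_-$ has modulus of continuity $O((\log\frac1t)^{-\alpha})$ on $\T$.
\end{theorem}

The map $f_-$ is not H\"older. Indeed $f_+^{-1}$ is $\frac12$-H\"older on the curve by Beurling's estimate, while $h$ is not H\"older because the critical chaos lives on a set of dimension zero (see \cite{BKNSW15}).

Now take two measures $\nu_1,\nu_2$, with homeomorphisms $h_1,h_2$. Call $\theta\in\T$ \emph{weldable} if there are conformal maps $f_1$ of $\D$ and $f_2$ of $\D_\infty$ onto the two sides of a conformally removable Jordan curve such that
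\[
\eta(s):=f_1(h_1^{-1}(s))=f_2(h_2^{-1}(s+\theta))\qquad(s\in\T)
\]
and $\eta$ is H\"older continuous.

\begin{theorem}\label{t:two}
Let $\nu_1,\nu_2$ have parameters $\gamma_1,\gamma_2\in[0,\sqrt2]$ and any joint law. The following hold almost surely.
\begin{itemize}
\item[(a)] If $\gamma_1\gamma_2<2$, every $\theta$ is weldable, with a H\"older exponent depending only on $\gamma_1,\gamma_2$.
\item[(b)] If $\gamma_1=\gamma_2=\sqrt2$, every $\theta$ outside a set of Hausdorff dimension zero is weldable. If moreover $\nu_1$ and $\nu_2$ are independent, then $\theta=0$ is weldable.
\end{itemize}
\end{theorem}

We do not know whether the exceptional set in (b) is empty, and we do not determine the best exponents. We also do not treat the scale-dependent parameters of \cite{T12}, or the critical case of the composition $h_1\circ h_2^{-1}$ considered in \cite{AJKS11} and \cite{T12}.

Below, $|I|$ is the length of an arc $I$, and $aI$ is the concentric arc of length $a|I|$.

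\section{The welding problem}\label{s:welding}

\subsection{The welding problem in our setting}

Let $\psi_1,\psi_2$ be orientation preserving homeomorphisms of $\T$. In the application $\psi_1=h_1^{-1}$ and $\psi_2=h_2^{-1}(\cdot+\theta)$. We call their common domain the \emph{seam}. An arc $J$ of the seam has length $|J|$ and \emph{$i$-size} $|\psi_i(J)|$. A \emph{solution} is a pair of conformal maps $f_1,f_2$ of $\D,\D_\infty$ onto the two sides of a Jordan curve $\Gamma$, with $f_2(\infty)=\infty$ and $f_1\circ\psi_1=f_2\circ\psi_2=:\eta$.

Fix integers $b,M\ge10$. A \emph{cell of level $k$} is a half-open $b$-adic arc of the seam of length $b^{-k}$. A \emph{jump} is a pair of adjacent cells of the same level whose $i$-sizes, for some $i$, differ by a factor larger than $M$. A cell is \emph{regular} if no two of its children form a jump.

The \emph{bad} cells form the smallest class that contains the irregular cells and every cell with at most one child outside the class. All other cells are \emph{good}. Thus a good cell is the root of an infinite binary tree of regular cells, and a bad cell is the root of a finite binary tree with irregular leaves.

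Fix also $m$ and $K$. Two cells are \emph{$i$-close} if their $i$-sizes, and the distance between their images under $\psi_i$, are at most $K$ times the smaller $i$-size. A \emph{circuit around a cell $J$} is a cyclic sequence of an even number, at most $2m$, of distinct good cells of one level, such that:
\begin{itemize}
\item consecutive cells are alternately $1$-close and $2$-close;
\item the cells and $J$ lie in an arc whose length and sizes are at most $1/100$;
\item the cells do not touch $J$, and an odd number of them lie on each side of $J$.
\end{itemize}
The pair $(\psi_1,\psi_2)$ has \emph{property (C)} if, for some $b,M,m,K$ and all large $n$, every cell of level $n$ has at least $n/2m$ circuits around it, of distinct levels at most $n$, whose cells are pairwise disjoint. This is a Borel condition on the pair.

\begin{theorem}\label{t:criterion}
Under property (C) there is a solution. Its curve is conformally removable, and $\eta$ is H\"older with an exponent depending only on $b,M,m,K$.
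\end{theorem}

\subsection{Main estimates}

Let $\nu$ be a probability measure on $\T$ with full support and no atoms. Consider a partition of $\T$ into consecutive arcs $V_1,\dots,V_N$, called \emph{pieces}, with indices taken modulo $N$. Put
\[
l_j=\log\frac1{\nu(V_j)},\qquad E=\frac12\sum_j|l_{j+1}-l_j|,\qquad
\bar\sigma_j=\max\{\nu(V_j),\nu(V_{j+1})\}.
\]
Let $\Lambda\ge1$. A number $\sigma_j$ \emph{shields} the common endpoint $z_j$ of $V_j$ and $V_{j+1}$ if, for every $r\le|V_j|+|V_{j+1}|$, some arc of length $r/2$ and mass at most $\sigma_j$ is within distance $\Lambda r$ of $z_j$. The number $\bar\sigma_j$ always shields $z_j$.

Let $H>0$ and $l\in\mathbb Z$. A number $r\in2^{\mathbb Z}$ with $r\le1/100$ is an \emph{$l$-branch} to the right of $z\in\T$ if:
\begin{itemize}
\item $[z-r,z]$ contains a piece and has mass at most $e^{-l}$;
\item $[z+r,z+2r]$ has mass at least $e^{H-l}$;
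\item every piece meeting $[z+r/2,z+4r]$ has mass larger than $e^{-l}$.
\end{itemize}
Branches to the left are defined symmetrically. Let $F(l)$ be the largest number of $l$-branches on one side of one point.

We call $\nu$ \emph{$\beta$-tame} if there are constants $C$, $H$ and, for each $\Lambda$, a constant $C_\Lambda$, such that all partitions with sufficiently many pieces and all shielding numbers $\sigma_j$ satisfy
\begin{align}
\sum_j\log\Big(1+\Big|\log\frac{|V_{j+1}|}{|V_j|}\Big|\Big)&\le C(E+N),\tag{T1}\\
\sum_j\log\frac{\bar\sigma_j}{\sigma_j}&\le\beta E+C_\Lambda N,\tag{T2}\\
\sum_{l\in\mathbb Z}F(l)&\le C(E+N).\tag{T3}
\end{align}
The required number of pieces may depend on $\nu$ and $\Lambda$. Lebesgue measure is $0$-tame. Condition (T2) is the count of necks described in the introduction. Condition (T3) excludes points with different power laws on the two sides, as in the non-weldable examples of Oikawa (\cite{O61}).

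\begin{theorem}\label{t:tame}
If $\gamma=\sqrt2$, the chaos $\nu$ is almost surely $\beta$-tame for every $\beta>1$. If $\gamma<\sqrt2$, it is almost surely $\beta$-tame for some $\beta=\beta(\gamma)<1$. The constants $C,H,C_\Lambda$ are deterministic.
\end{theorem}

\begin{theorem}\label{t:det}
Suppose that the image of Lebesgue measure under $\psi_i$ is $\beta_i$-tame, for $i=1,2$.
\begin{itemize}
\item[(a)] If $\beta_1+\beta_2<2$, then $(\psi_1,\psi_2)$ has property (C), with $b,M,m,K$ depending only on the $\beta_i$ and the constants of tameness.
\item[(b)] If $\beta_1,\beta_2<3/2$, then $(\psi_1,\psi_2(\cdot+\theta))$ has property (C) for all $\theta$ outside a set of Hausdorff dimension zero.
\end{itemize}
\end{theorem}

\subsection{Solution of the welding problem}

For a cell $J$ let $\zeta_1(J)\in\D$ and $\zeta_2(J)\in\D_\infty$ be the points at distance $|\psi_i(J)|$ from the circle on the ray through the midpoint of $\psi_i(J)$. Given a solution, we use the metrics
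\[
\rho(w)=\frac{R}{(|w-w_0|+r)(|w-w_0|+R)},\qquad \dist(w_0,\Gamma)\le r\le R,\quad r>0.
\]
They satisfy $\int_{\mathbb C}\rho^2\le C(1+\log\frac Rr)$.

\begin{lemma}\label{l:modulus}
Suppose we are given a solution, a metric $\rho$ as above, and $q$ circuits around $J$ with pairwise disjoint cells. Then there is a closed curve that separates $\eta(J)$ from $\infty$, passes through $f_1(\zeta_1(J'))$ for all cells $J'$ of one of the circuits, and has $\rho$-length at most $C(q^{-1}\int\rho^2)^{1/2}$. Here $C=C(b,M,m,K)$.
\end{lemma}

\begin{proof}
Fix a binary tree of regular cells below each cell of each circuit. Every child of a regular cell has between $c$ and $1-c$ times its $i$-size, where $c=1/(bM^b)$. So $\zeta_i$ moves a bounded hyperbolic distance from parent to child, and a unit hyperbolic ball contains $\zeta_i(I)$ for only boundedly many cells $I$ of the trees.

Put $a_i(I)=\rho(w)\dist(w,\Gamma)$ with $w=f_i(\zeta_i(I))$. Both factors in the denominator of $\rho$ are $1$-Lipschitz and at least $\dist(\cdot,\Gamma)$. By Koebe's theorem, the image of a geodesic of bounded length starting at $\zeta_i(I)$ has $\rho$-length at most $Ca_i(I)$, and $\sum_{i,I}a_i(I)^2\le C\int\rho^2$. Choose a circuit whose trees contribute at most a fraction $1/q$ of this sum.

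In each of its trees choose a uniformly random infinite branch. It converges to a point $s$ of the seam. For $i=1,2$ join the successive points $\zeta_i(I)$ of the branch by geodesics; the images of the two paths meet at $\eta(s)$. Join also the points $\zeta_i$ of those consecutive cells of the circuit that are required to be $i$-close. The images form a closed curve. A cell $I$ at depth $d(I)$ is used with probability $2^{-d(I)}$, and $\sum_I4^{-d(I)}\le4m$. The Cauchy--Schwarz inequality now bounds the expected $\rho$-length as claimed.

An odd number of the arcs in $\D_\infty$ connect the two sides of $\psi_2(J)$. Hence the curve crosses the image of the ray from any point of $\psi_2(J)$ to $\infty$ an odd number of times, counted modulo $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:criterion}]
\emph{Existence.} Let $\psi_i^{j}$ agree with $\psi_i$ at the endpoints of the cells of level $j$ and be linear on these cells. These maps are bi-Lipschitz, so they have a solution $(f_1^j,f_2^j,\eta^j)$ (see \cite{LV73}). Normalize it by $f_2^j(z)=z+O(1/z)$. Circuits of level at most $j$ remain circuits for $(\psi^j_1,\psi^j_2)$.

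Let $J$ be a cell of large level $n\le j$. Apply Lemma \ref{l:modulus} with $w_0\in\eta^j(J)$, $r=\diam\eta^j(J)$ and $R=4$. The curve constructed there lies in a fixed disk. If $d$ is its largest distance from $w_0$, then $d\ge r/2$ and the curve has length at least $d$. So its $\rho$-length is bounded below. It follows that $n\le C(1+\log\frac4r)$, that is, $\diam\eta^j(J)\le Ce^{-cn}$.

A subsequence of $\eta^j$ therefore converges uniformly to a H\"older function $\eta$. By the maximum principle $f_i^j\to f_i$ uniformly, and $f_i\circ\psi_i=\eta$. The map $f_2$ is conformal by the normalization. Hence $\eta$ and $f_1$ are not constant. By Hurwitz's theorem $f_1$ is conformal and the images of $f_1$ and $f_2$ are disjoint.

Suppose $\eta(s)=\eta(s')=w$ with $s\ne s'$. The chord from $\psi_1(s)$ to $\psi_1(s')$ is mapped by $f_1$ to a Jordan curve through $w$. One of the two parts of $\D$ is mapped inside this curve, while $f_2(\D_\infty)$ lies outside. So $\eta\equiv w$ on the corresponding arc, which is impossible for a nonconstant $f_1$. Thus $\eta$ is injective and we have a solution.

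\emph{Removability.} Let $\Phi$ be a homeomorphism of the sphere that is conformal off $\Gamma$. We may assume $\Phi(\infty)=\infty$, so that $(\Phi\circ f_1,\Phi\circ f_2)$ is also a solution. For $\zeta\in\D$ put $\delta(\zeta)=\dist(f_1(\zeta),\Gamma)$ and $\tilde\delta(\zeta)=\dist(\Phi(f_1(\zeta)),\Phi(\Gamma))$.

Let $J'$ be a cell of a circuit around $J$ and let $\zeta=\zeta_1(J')$. Apply Lemma \ref{l:modulus} with $q=1$, $w_0=f_1(\zeta)$, $r=\delta(\zeta)$ and $R=Ar$. The curve has $\rho$-length at most $C(1+\log A)^{1/2}$, whereas a path from $w_0$ to distance $R$ has $\rho$-length at least $\frac12\log A$. For a large constant $A$ the curve, and hence $\eta(J)$, lies in $B(w_0,A\delta(\zeta))$. The same argument applies to the second solution.

Let $\zeta$ now range over a maximal hyperbolically $1$-separated subset of $\D$. After enlarging $A$, property (C) shows that every point of $\Gamma$ lies in infinitely many of the sets
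\[
\Gamma_\zeta=\{w\in\Gamma:\ |w-f_1(\zeta)|\le A\delta(\zeta),\ |\Phi(w)-\Phi(f_1(\zeta))|\le A\tilde\delta(\zeta)\}.
\]
By Koebe's theorem $\sum\delta(\zeta)^2$ and $\sum\tilde\delta(\zeta)^2$ are finite. So $\Gamma$ has zero area, and $\sum\delta(\zeta)\tilde\delta(\zeta)<\infty$. The latter implies that, for almost every horizontal or vertical line, the sum of $\tilde\delta(\zeta)$ over the sets $\Gamma_\zeta$ meeting the line is finite. Hence $\Phi$ maps the intersection of the line with $\Gamma$ to a set of zero length. Since $|\Phi'|^2$ has finite integral over bounded subsets of $\mathbb C\setminus\Gamma$, the map $\Phi$ is absolutely continuous on almost all such lines. By Weyl's lemma it is conformal.
\end{proof}

\section{Random measure}\label{s:measure}

\subsection{Construction of the measure}

Let $0<\gamma\le\sqrt2$. Fix a smooth even $\varphi\ge0$ supported in $[-\frac14,\frac14]$ with $\int\varphi^2=1$, and put $k=\varphi*\varphi$. With a white noise $W$ on $\T\times[0,\infty)$ set
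\[
X_t(x)=X_0(x)+\int_0^t\!\!\int_\T e^{s/2}\varphi(e^s(x-u))\,W(du\,ds).
\]
Here $X_0$ is an independent stationary Gaussian field whose covariance has Fourier coefficients $|n|^{-1}\int_{|n|}^\infty\hat k$ for $n\neq0$, and $0$ for $n=0$. These are nonnegative and decay rapidly, so $X_0$ is smooth. The covariance of $X_\infty$ has coefficients $|n|^{-1}\int_0^\infty\hat k=1/(2|n|)$ for $n\ne0$. Thus $X_\infty$ is the field of Section \ref{s:results}, up to an additive constant.

Let $\mu$ be the limit of $e^{\gamma X_t-\gamma^2t/2}dx$, with the extra factor $\sqrt t$ when $\gamma=\sqrt2$. The law of $\mu/\mu(\T)$ does not depend on the approximation (\cite[Theorem 1.1]{JuS17}), so we may take $\nu=\mu/\mu(\T)$.

We have $d\mu=e^{\gamma X_t-\gamma^2t/2}d\mu_t$, where $\mu_t$ is built in the same way from the noise with $s>t$. For an arc $Q$ of length $e^{-t}\le\frac12$ put $Z_Q=\mu_t(Q)/|Q|$. By scaling, its law does not depend on $Q$, and
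\begin{equation}\label{e:moments}
\E Z_Q^p<\infty\qquad\text{for all }-\infty<p<2/\gamma^2.
\end{equation}
See \cite{K85} and \cite{RV14} for $\gamma<\sqrt2$, and \cite[Theorems 4, 5 and Corollary 6]{DRSV14} for $\gamma=\sqrt2$. The variable $Z_Q$ is an increasing function of the noise in
\begin{equation}\label{e:region}
\{(u,s):\ e^{-s}\le|Q|,\ \dist(u,Q)\le e^{-s}/4\}.
\end{equation}

\subsection{Properties}

Fix a dyadic grid on $\T$, rotated by an angle $\tau$, with half-open intervals. For an interval $Q$ of length $e^{-t}$ and a point $x_Q\in Q$ to be chosen later, put
\[
S(Q)=(1+\gamma^2/2)t-\gamma X_t(x_Q)+\log\mu(\T).
\]
Fix $\Lambda$ and let $\Lambda_1=10^4\Lambda$. A dyadic interval $Q'$ is \emph{near} $Q$ if $Q'\subset\Lambda_1Q$ and the two lengths differ by a factor at most $\Lambda_1$. Let $\omega_Q$ be the oscillation of $X_s(x)$ over $x\in\Lambda_1Q$ and $s\ge0$ with $|s-t|\le\log\Lambda_1$. Define
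\[
\xi_Q=C\Big(1+\omega_Q+\sum_{Q'\text{ near }Q,\ |Q'|\le1/2}\log^+\frac1{Z_{Q'}}\Big).
\]
If $C=C(\Lambda)$ is large, then for $Q'$ near $Q$ (with $|Q'|\le\frac12$ where $Z_{Q'}$ occurs)
\begin{gather}
|S(Q')-S(Q)|\le\xi_Q,\qquad|\log\nu(Q')+S(Q)-\log Z_{Q'}|\le\xi_Q,\label{e:near}\\
S(Q)\ge\log\frac1{\nu(Q')}-\xi_Q.\label{e:light}
\end{gather}

\begin{lemma}\label{l:xi}
For every $\lambda$ there is $C$ such that $\E\exp(\lambda\sum_{Q\in\Theta}\xi_Q)\le C^{|\Theta|}$ for all finite sets $\Theta$ of dyadic intervals.
\end{lemma}

\begin{proof}
We first show that, for finitely many numbers $a_Q\ge0$,
\begin{equation}\label{e:osc}
\E\exp\sum a_Q\omega_Q\le\exp\Big(C\sum(a_Q+a_Q^2)\Big).
\end{equation}
By scaling and smoothness $\E\omega_Q\le C$. By the Borell--TIS inequality it suffices to bound the variance of $\sum a_QI_Q$ by $C\sum a_Q^2$, where $I_Q$ is any increment of $X$ entering $\omega_Q$.

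The contribution of $X_0$ has standard deviation at most $C\sum a_Q|Q|\le C(\sum a_Q^2)^{1/2}$. The rest of $I_Q$ is $\int f_Q\,dW$, with $|f_Q(u,s)|\le Ce^{3s/2}|Q|\chi_Q$. Here $\chi_Q$ is the indicator of $\{e^s|Q|\le C,\ \dist(u,Q)\le Ce^{-s}\}$. The sum of $(e^s|Q|)^{3/2}\chi_Q$ over all dyadic $Q$ is bounded. So Cauchy--Schwarz gives
\[
\int\Big(\sum a_Qf_Q\Big)^2\le C\sum a_Q^2\int e^s(e^s|Q|)^{1/2}\chi_Q\,du\,ds\le C\sum a_Q^2 ,
\]
which proves \eqref{e:osc}.

By H\"older's inequality it remains to treat $\sum_\Theta\log^+(1/Z_Q)$, and we may assume that the generations of the intervals of $\Theta$ are congruent modulo $3$. Let $\mathcal T$ consist of the intervals of such generations that contain a member of $\Theta$. From each $Q\in\Theta$ start a walk that moves from an interval to its third or sixth eighth with equal probabilities, and stops on leaving $\mathcal T$. Let $v(I)$ be the expected number of walks visiting $I$. Then $v\le2$.

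Fewer than $|\Theta|$ members of $\mathcal T$ have both successors in $\mathcal T$, and from the others a walk leaves $\mathcal T$ with probability at least $\frac12$. Hence $\sum_{\mathcal T}v\le4|\Theta|$. Since $Z_I\ge ce^{-\gamma\omega_I}Z_{I'}$ for a successor $I'$ of $I$,
\[
\sum_{Q\in\Theta}\log^+\frac1{Z_Q}\le\sum_{I\in\mathcal T}v(I)(C+\gamma\omega_I)+\sum_{I\text{ terminal}}v(I)\log^+\frac1{Z_I}.
\]
The first sum is handled by \eqref{e:osc}. The terminal intervals have disjoint closures, so their variables $Z_I$ are independent by \eqref{e:region}. Their weights add up to $|\Theta|$. Thus \eqref{e:moments} and Jensen's inequality handle the second sum.
\end{proof}

\section{Decoupling}\label{s:decoupling}

In this section we prove Theorem \ref{t:tame}. Put $\delta=\min\{1,\frac14(2/\gamma^2-1)\}$, so that $\delta=0$ exactly in the critical case. Fix $0<\epsilon\le1/100$, with $\epsilon\le\delta$ if $\delta>0$. Let $\lambda$ be a large absolute constant.

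\subsection{A first moment over trees}

A \emph{tree} $\cH$ is a finite set of dyadic intervals closed under taking parents. For $Q\in\cH$ let $x_Q$ be the center of the leftmost leaf in $Q$. A node is \emph{thin} if it is not the root, has exactly one child in $\cH$, and is adjacent to no node of the same length.

A \emph{decoration} consists of a set $\Theta\subset\cH$ containing all nodes that are not thin together with their children, and a set $\cP$ of dyadic intervals, each near some node of $\Theta$. From each thin node of $\Theta$ a path leads down to the next node of $\Theta$. We call this path a \emph{tube} $e$. It has $\ell_e$ steps, and $\Delta_e$ denotes the value of $S$ at its bottom minus the value at its top. The decoration is \emph{admissible} if:
\begin{itemize}
\item[(A1)] the leaves and the members of $\cP$ have length at most $\frac12$ and disjoint closures, and these closures meet no closure of a thin node of equal or smaller length;
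\item[(A2)] on each tube, $S$ attains its minimum at one of the two ends.
\end{itemize}
Put $\Xi=\sum_{Q\in\Theta}\xi_Q$, write $\Delta^-=\max\{-\Delta,0\}$, and define
\[
G=\sum_e\Big(-\Delta_e+\delta\Delta_e^--\epsilon|\Delta_e|+\tfrac14\log(1+\ell_e)\Big)
+(1-\epsilon)\sum_{P\text{ a leaf or in }\cP}\log Z_P+\lambda\Xi .
\]

\begin{proposition}\label{p:moment}
There is $C_1=C_1(\gamma,\epsilon,\Lambda)$ such that the sum of $e^{G-C_1|\Theta|}$ over all trees and admissible decorations has expectation at most $1$.
\end{proposition}

\begin{proof}
Fix a tree and a decoration satisfying (A1). The point $x_Q$ is constant along a tube. The step leaving a thin node $Q$ is determined by the noise with $|Q|/2\le e^{-s}\le|Q|$ and $|u-x_Q|\le e^{-s}/4$. These regions, and the regions \eqref{e:region} of the leaves and members of $\cP$, do not overlap.

We have $e^{-\sum\Delta_e}=2^{-\sum\ell_e}\,d\tilde{\mathbb P}/d\mathbb P$, where under $\tilde{\mathbb P}$ the noise has the drift $\gamma e^{s/2}\varphi(e^s(x_Q-u))$ in the region of each step. This drift is nonnegative, so it can only increase the variables $Z$. It adds to $dX_s(x)/ds$ a bounded function with $x$-derivative $O(e^s)$, so it changes each $\omega_Q$ by a bounded amount. Hence Lemma \ref{l:xi} also holds under $\tilde{\mathbb P}$.

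Under $\tilde{\mathbb P}$ the variables $Z_P$ in $G$ keep their law. Along the tubes, $S$ performs Gaussian random walks whose steps have mean $(1-\gamma^2/2)\log2$ and variance $\gamma^2\log2$. All these walks and variables are independent. With $p=1+\epsilon$ we claim that
\begin{equation}\label{e:walk}
\tilde\E\big[e^{p(\delta\Delta_e^--\epsilon|\Delta_e|)};\ \text{(A2) holds for }e\big]\le C\ell_e^{-3/2}.
\end{equation}
If $\gamma=\sqrt2$ the walk is centered. Then \eqref{e:walk} follows by time reversal from the ballot estimate
\[
\mathbb P(B_1,\dots,B_\ell\ge0,\ B_\ell\le a)\le C(1+a)^2\ell^{-3/2}\qquad(a\ge0)
\]
for a centered Gaussian walk $B$ started at $0$ (see \cite{AS14}). If $\gamma<\sqrt2$ the integrand is at most $e^{-p\delta\Delta_e}+e^{-p\epsilon\Delta_e}$. Its expectation decays exponentially in $\ell_e$, because $p\delta$ and $p\epsilon$ lie in $(0,2/\gamma^2-1)$.

Now use H\"older's inequality with exponent $p$ to separate $e^{\lambda\Xi}$ from the other factors. Since $p(1-\epsilon)<1$, we obtain from \eqref{e:moments}
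\[
\E[e^G;\text{(A2)}]\le C^{|\Theta|}\prod_e2^{-\ell_e}\,\ell_e^{\frac14-\frac3{2p}} .
\]
For a given value of $|\Theta|$ and a given list of tube lengths, there are at most $C^{|\Theta|}\prod2^{\ell_e}$ decorated trees. As $\frac3{2p}-\frac14>1$, summing over the lengths gives $C^{|\Theta|}$. The claim follows for large $C_1$.
\end{proof}

\subsection{The tree of a partition}

Let $\Omega_\tau(\cH)$ be the sum of $e^{G-C_1|\Theta|}$ over the admissible decorations of $\cH$ in the grid rotated by $\tau$. Almost surely $\Omega:=\int_0^1\sum_\cH\Omega_\tau(\cH)\,d\tau<\infty$. Fix such a realization and a partition into $N$ pieces.

Cut each piece into two halves of equal mass, and sample a \emph{marked point} from $\nu$ in each half, independently. Choose $\tau$ uniformly. The marked points cut $\T$ into $2N$ \emph{gaps}. A gap is \emph{inner} if its endpoints lie in the same piece, and \emph{outer} otherwise.

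For a marked point $x$, let $w_x$ be the largest dyadic interval containing $x$ such that $100w_x$ contains no other marked point. Let $\cH$ be the tree with these leaves. They satisfy (A1). Write $Q(x,r)$ for the largest dyadic interval of length at most $r$ containing $x$.

Let $\Theta_0$ consist of the nodes of length at least $\frac12$, and of the nodes $Q$ for which the marked points in $300Q$ do not all lie in one child of $Q$. Then $\Theta_0$ contains the nodes that are not thin and their children. It also contains $Q(x,|g|)$ whenever $x$ is an endpoint of a gap $g$.

If $Q\in\Theta_0$ is small, then $300Q$ contains a point of the grid of mesh $|Q|/2$ that lies in a gap of length at most $300|Q|$. A gap $g$ contains on average $2|g|/|Q|$ such grid points. Summing over the generations with $|Q|\ge|g|/300$ shows that $|\Theta_0|\le CN$ with probability at least $\frac34$.

Let $l(x)=l_j$ for $x\in V_j$. Given $\tau$, the probability $\pi_\tau(\cH)$ of obtaining $\cH$ is at most $2N\prod_x2\nu(w_x)e^{l(x)}$. The event $\pi_\tau(\cH)<\Omega_\tau(\cH)/4\Omega$ has probability at most $\frac14$. So, if $N$ is large, we can fix the marked points and $\tau$ such that $|\Theta_0|\le CN$ and every admissible decoration satisfies
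\begin{equation}\label{e:select}
G\le\sum_x\big(\log\nu(w_x)+l(x)\big)+C_1|\Theta|+3N.
\end{equation}

We rewrite this for decorations with $\Theta\supset\Theta_0$. The constants in $O(\Xi)$ below are absolute. Let $g_x$ be the gap to the left of $x$, let $Q_x=Q(x,|g_x|)$, and let $k(x)$ be the smaller of the values of $l$ at the endpoints of $g_x$. Put
\[
D=\sum_x(S(Q_x)-k(x))^+,\qquad U=\sum_e\Delta_e^-.
\]
We call the term of $D$ indexed by $x$ the \emph{excess} of $g_x$. Note that $\sum(l(x)-k(x))=E$. Since $\nu(g_x)\le2e^{-k(x)}$, inequality \eqref{e:light} gives
\begin{equation}\label{e:D}
\sum_x(S(Q_x)-l(x))=D-E+O(\Xi).
\end{equation}
Consider the paths from $Q_x$ down to $w_x$. A node lies at most on the path of its leftmost marked point, and a thin node does lie on that path. Therefore
\begin{equation}\label{e:rays}
\sum_e\Delta_e=\sum_x(S(w_x)-S(Q_x))+O(\Xi).
\end{equation}
The leaf $w_x$ is comparable to the shorter of the two gaps at $x$. It is contained in the union of these gaps, and hence in two adjacent pieces. So \eqref{e:near} gives
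\begin{equation}\label{e:leaves}
\sum_x(S(w_x)-l(x))^+\le2D+O(\Xi),\qquad\sum_x\log Z_{w_x}\le2D+2E+O(\Xi).
\end{equation}
In particular
\begin{equation}\label{e:tv}
\sum_e|\Delta_e|=2U+\sum_e\Delta_e\le2U+D+E+O(\Xi).
\end{equation}
Substitute $\log\nu(w_x)=\log Z_{w_x}-S(w_x)+O(\xi_{w_x})$ in \eqref{e:select} and use \eqref{e:D}--\eqref{e:tv}. As $\lambda$ is large, we get
\begin{multline}\label{e:master}
D+\delta U+\tfrac14\sum_e\log(1+\ell_e)+(1-\epsilon)\sum_{P\in\cP}\log Z_P+\tfrac\lambda2\Xi\\
\le E+3\epsilon(D+E)+2\epsilon U+C_1|\Theta|+3N.
\end{multline}

The \emph{standard decoration} has $\cP=\emptyset$, and $\Theta$ is obtained from $\Theta_0$ by adding, on each tube, a node where $S$ is minimal. It is admissible and $|\Theta|\le2|\Theta_0|$.

Consider a tube of $\Theta_0$ with top $Q$ and minimal node $Q^*$. Its contribution to $U$ is $S(Q)-S(Q^*)$. Since $Q$ is thin and belongs to $\Theta_0$, some gap $g_x$ with $|Q|\le|g_x|\le300|Q|$ has an endpoint in $Q$. This endpoint lies in $Q^*$. So $S(Q^*)\ge k(x)-O(\xi_{Q^*})$ by \eqref{e:light}, while $S(Q)\le S(Q_x)+\xi_Q$. Each gap is used at most $18$ times. Hence
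\begin{equation}\label{e:U}
U\le18D+O(\Xi).
\end{equation}
For the standard decoration \eqref{e:master} now becomes
\begin{equation}\label{e:final}
(1-39\epsilon)D+\delta U+\tfrac14\sum_e\log(1+\ell_e)+\tfrac\lambda4\Xi\le(1+3\epsilon)E+CN.
\end{equation}
In particular $D$, $\Xi$, $\sum|\Delta_e|$ and $\sum\log(1+\ell_e)$ are at most $C(E+N)$.

\subsection{Proof of Theorem \ref{t:tame}}

The case $\gamma=0$ is Lebesgue measure. For (T1) and (T3) we take $\Lambda=1$ and a fixed $\epsilon$.

\medskip\noindent\emph{Proof of (T1).} For a marked point $x$ with adjacent gaps $g,g'$, let $p_x$ be the path between $Q(x,|g|)$ and $Q(x,|g'|)$. If a step of $p_x$ leaves the node $Q$, then $x$ is the first or last marked point of $Q$. So each step belongs to at most two of these paths, and
\[
\sum_x\log\Big(1+\Big|\log\frac{|g|}{|g'|}\Big|\Big)\le2\sum_e\log(1+\ell_e)+C|\Theta|\le C(E+N).
\]
Each piece contains its inner gap and is covered by three consecutive gaps. This gives (T1).

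\medskip\noindent\emph{Proof of (T2).} Let $\Sigma$ be the left side of (T2), and split $D=D_{\rm in}+D_{\rm out}$ according to the type of gap. The outer gap $g$ containing $z_j$ has length at most $|V_j|+|V_{j+1}|$. By shielding and \eqref{e:light}, its excess is at least $\log(\bar\sigma_j/\sigma_j)$, up to an error $\xi$. Thus $\Sigma\le D_{\rm out}+O(\Xi)$.

Next let $g'$ be the inner gap of the heavier of $V_j,V_{j+1}$, and let $x$ be the common endpoint of $g$ and $g'$. At the node $Q=Q(x,\max\{|g|,|g'|\})$, shielding gives $S(Q)\ge\log(1/\sigma_j)-\xi_Q$. At $Q(x,|g'|)$ the value of $S$ is at most $\log(1/\bar\sigma_j)$ plus the excess of $g'$, again up to an error $\xi$. These two nodes coincide or are the top and bottom of $p_x$. Summing over $j$ gives $\Sigma\le2U+2D_{\rm in}+O(\Xi)$.

Insert both bounds in \eqref{e:final}:
\[
(1-39\epsilon)(1+\delta/2)\,\Sigma\le(1+3\epsilon)E+CN.
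\]
Since $\epsilon$ is arbitrarily small, (T2) holds for every $\beta>(1+\delta/2)^{-1}$.

\medskip\noindent\emph{Proof of (T3).} Take $H=4C_1+4$. For each $l$ fix a point $z$ and a side attaining $F(l)$; we describe the case of the right side. For a branch $r$ let $x',x''$ be the marked points of a piece in $[z-r,z]$. Call the branch \emph{free} if $[z+r/2,z+4r]$ contains no marked point.

Suppose that this arc contains a marked point $x$, and use the standard decoration. Then $l(x)<l$. The node $Q=Q(x,r)$ belongs to $\Theta_0$, and $S(Q)\ge l-\xi_Q$. Following the path from $Q$ to $w_x$, we find that $l$ lies in one of the following intervals:
\begin{itemize}
\item the interval $[l(x),S(w_x)]$;
\item the interval between the values of $S$ at the two ends of a tube on the path;
\item the interval $[S(Q')-\xi_{Q'},S(Q')+\xi_{Q'}]$ for a node $Q'\in\Theta$ on the path.
\end{itemize}
For fixed $l$, the paths of branches $r$ and $r'\le r/16$ are disjoint. By \eqref{e:leaves}, the number of branches that are not free, summed over $l$, is at most $C(D+\sum|\Delta_e|+\Xi)\le C(E+N)$.

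For a free branch choose a dyadic interval $P$ of length $r/8$ that meets $[z+r,z+2r]$ and has mass at least $e^{H-l}/9$. Let $l_P$ be the largest $l$ for which $P$ is chosen, and put $Q_P=Q(x',r)\in\cH$ for that choice. The interval $P$ is chosen for at most $l_P+\log\nu(P)-4C_1$ values of $l$, and at most once for each.

The arc $3P$ contains no marked point, while $x'$ and $x''$ are within distance $24|P|$ of $P$. Hence $P$ touches no leaf and no node of equal or smaller length, and it touches only boundedly many other chosen intervals. So the chosen intervals split into boundedly many families $\cP$ satisfying (A1).

For one such family, add the nodes $Q_P$ to $\Theta_0$, and then add a minimal node on each tube. This decoration is admissible, with $|\Theta|\le CN+2|\cP|$. Every node $Q$ of a tube starting at $Q_P$ contains $x'$, so $S(Q)\ge l_P-\xi_Q$ by \eqref{e:light}. Thus \eqref{e:U} holds with the extra term $\sum_P(S(Q_P)-l_P)$. By \eqref{e:near} and \eqref{e:light},
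\[
(1-\epsilon)\log Z_P-2\epsilon(S(Q_P)-l_P)\ge\tfrac12(l_P+\log\nu(P))-O(\xi_{Q_P}).
\]
Therefore \eqref{e:master} gives $\sum_{P\in\cP}(l_P+\log\nu(P)-4C_1)\le C(E+N)$. This bounds the number of free branches and completes the proof.\qed

\section{The exploration}\label{s:explore}

From now on the argument is deterministic. Let $\psi_1,\psi_2$ be as in Theorem \ref{t:det}. We apply (T1)--(T3) to the images of partitions of the seam; the mass of $\psi_i(J)$ is $|J|$. The constants are chosen in the order $m\ge10$, $b\ge100m$, $M$, and finally $K$. Terms $O(1)$ are uniform in $n$, in the initial cell, and under rotations of the argument of $\psi_2$.

\subsection{Necks and defects}

An \emph{$i$-annulus} with center $x$ and radii $\varrho<\varrho'<\frac12$ has two \emph{sides}, $\psi_i^{-1}[x-\varrho',x-\varrho]$ and $\psi_i^{-1}[x+\varrho,x+\varrho']$, and a \emph{core} $\psi_i^{-1}[x-\varrho,x+\varrho]$. It is an \emph{$i$-neck of level $k$} if $\varrho'=5M^2\varrho$, both sides have length at most $b^{-k-1}$, and the core has length at least $b^{-k}$.

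A \emph{defect of level $k$} is the center of a bad cell of level $k$, or a point on a side of a neck of level $k$. Its \emph{support} is the arc of length $b^{-k}$ centered at it.

\begin{lemma}\label{l:defects}
Let $\kappa>0$ and let $M$ be large in terms of $b$ and $\kappa$. Let $\mathcal F$ be a finite set of defects with non-overlapping supports. Let $T$ be the number of cells that contain a defect of $\mathcal F$ of the same or a higher level. Then $|\mathcal F|\le\kappa T+O(1)$.
\end{lemma}

\begin{proof}
A side of a neck of level $k$ is covered by two cells of level $k+1$, such that the next cell lies in the core. One of the first two has size more than $M^2$ times that of the third. So the support of the defect contains a jump. For a bad cell, take a finite binary tree with irregular leaves and choose a jump among the children of each leaf. We obtain $J\ge|\mathcal F|$ disjoint jumps.

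Form a partition by splitting every cell that properly contains a cell of one of these jumps. At most $3T+2J$ cells are split. Hence $N\le b(3T+2J)$ and $E\le(3T+2J)\log b$. Each jump is a pair of adjacent pieces. Unless $N=O(1)$, (T1) gives $J\log\log M\le Cb(3T+2J)$.
\end{proof}

\subsection{The rules}

Fix a cell of level $n$, with center $y$, and a large $k_0$. For a finite set $Y$, call a cell \emph{occupied} if it meets $Y$. Let $A_k(Y)$ be the union of the occupied cells of level $k$ and their neighbors.

Put $Y_{n+1}=\{y\}$. For $k=n,n-1,\dots,k_0$, start from $Y=Y_{k+1}$. While fewer than $m$ cells of level $k$ are occupied, apply one of the following rules if possible.
\begin{itemize}
\item[(R1)] If a cell of level $k$ adjacent to $A_k(Y)$ contains a defect of level $k$, add this defect to $Y$.
\item[(R2)] If a neck of level $k$ has one side in $A_k(Y)$, and its other side has a point outside $A_k(Y)$, add this point to $Y$.
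\end{itemize}
Let $Y_k$ be the final set, let $A_k=A_k(Y_k)$, and let $r_k$ be the number of components of $A_k$. The level $k$ is \emph{closed} if neither rule applies to $Y_k$. Otherwise exactly $m$ cells are occupied. Note that $A_{k+1}$ lies in $A_k$, at distance at least $b^{-k}/2$ from its complement.

A point added at level $k$ is at distance at least $b^{-k}$ from all earlier points. So the added defects have non-overlapping supports, and $T\le m(n+1)$. By Lemma \ref{l:defects}, for large $M$ and $n$,
\begin{equation}\label{e:few}
|Y_{k_0}|\le n/m .
\end{equation}

Two components of $A_k$ are \emph{$i$-linked} if they contain the two sides of an $i$-neck of level $k$. A neck of a higher level with sides in different components of $A_k$ is also a neck of level $k$. By induction, the components of $A_k$ are connected by links. Necks of high level are uniformly small. So we can choose $k_0$ such that $A_{k_0}$, with several further cells on each side, lies in an arc of length and sizes at most $1/100$.

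Each component of $A_k$ has length at most $3mb^{-k}$, so it meets at most two cells of level $k-1$. Consequently,
\begin{equation}\label{e:wide}
\text{if the level $k-1$ is not closed and $Y_{k-1}=Y_k$, then $r_k\ge m/2$.}
\end{equation}

\subsection{Counting the links}

The next lemma will also be applied to sets other than those produced by the rules.

\begin{lemma}\label{l:width}
Let $I\subset\{1,2\}$ and $\sum_{i\in I}\beta_i<\beta<2$, and let $b$ be large in terms of $m$ and $\beta$. Let $y\in Y_n\subset\dots\subset Y_{k_0}$ with $|Y_{k_0}|\le n$. Suppose that each $Y_k$ occupies at most $m$ cells of level $k$, and that the $r_k$ components of $A_k=A_k(Y_k)$ are connected by $i$-links with $i\in I$. Then $\sum_kr_k\le7n/(2-\beta)$ for large $n$.
\end{lemma}

\begin{proof}
Cut the seam at the endpoints of the components of all the $A_k$. For $k>k_0$, such an endpoint separates an inside piece, of length between $b^{-k}/2$ and $3mb^{-k}$, from an outside piece, of length between $b^{-k}$ and $3mb^{1-k}$. With $\Sigma=\sum_{k>k_0}r_k$ we therefore have
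\[
N\le2\Sigma+2m,\qquad E\le\Sigma\log(6mb)+O(1).
\]
The outside piece has length at least $b^{1-k}/2$ unless both of its ends lie on $A_k$. There are at most $r_k-r_{k-1}+|Y_{k-1}\setminus Y_k|$ such exceptional pieces at level $k$, hence at most $n$ in total.

Fix $i\in I$ and $k>k_0$, and group the components of $A_k$ into classes connected by $i$-links. Let $z$ be an endpoint of a component, other than the leftmost and rightmost endpoints of its class. We claim that $\psi_i(z)$ is shielded by $3mb^{-k}$, with $\Lambda=m$.

All sizes and distances here are measured after applying $\psi_i$. By the definition of a neck, the distance between two linked components is at most the size of either. The outside piece at $z$ lies between two linked components of the class, and the inside piece lies in a component. So, for each $r$ in the definition of shielding, the class contains a component of size at least $r/2$. Follow a chain of links from the component of $z$ to the first such component. The earlier components, and the spaces crossed, have size less than $r/2$. We thus find, within distance $mr$, an arc of size $r/2$ and mass at most $3mb^{-k}$. This proves the claim.

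A class of $q$ components has $2q-2$ such endpoints. Since the links connect all components, summing over the classes and over $i\in I$ gives at least $2r_k-2$. Each contributes at least $\log(b/6m)$ to (T2), unless its outside piece is exceptional. At all other endpoints we use $\sigma_j=\bar\sigma_j$. Adding (T2) over $i\in I$ gives
\[
(2\Sigma-6n)\log\frac b{6m}\le E\sum_{i\in I}\beta_i+2C_mN .
\]
For large $b$ this implies $2\Sigma-6n\le\beta\Sigma+O(1)$.
\end{proof}

\subsection{Circuits at closed levels}

\begin{lemma}\label{l:circuits}
For large $K$ and $n$, all but at most $n/2m$ closed levels $k$ carry a circuit around the initial cell, made of cells of level $k$ adjacent to $A_k$.
\end{lemma}

\begin{proof}
Let $k$ be closed. An \emph{end} is a cell of level $k$ outside $A_k$ that touches $A_k$ on exactly one side. The ends are good, by (R1). There are at most $2m$ of them, with an odd number on each side of $y$.

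Let $A^i$ be the union of $A_k$, the cells that touch $A_k$ on both sides, and the part of each end between $A_k$ and its $\psi_i$-midpoint. The boundary of $A^i$ consists of these midpoints. Fix a large $L$. Call $k$ \emph{skew} if, for some $i$, there is an $i$-annulus with radii $\varrho$ and $L\varrho\le1/100$ whose core contains a cell of level $k$, with one side in $A^i$ and the other disjoint from $A^i$.

\medskip\noindent\emph{A closed level that is not skew carries a circuit.} Fix $i$ and work in the coordinate $\psi_i$. Put $K_j=L^{4mj}$. We pair the ends one after another. At step $j$ take an unpaired end of smallest size $\varrho$. We claim that the midpoint of another unpaired end lies within distance $K_j\varrho$ of its midpoint.

Suppose not. Among the $4m$ consecutive annuli of ratio $L$ between the radii $K_{j-1}\varrho$ and $K_j\varrho$, one has no midpoint on its sides. The two midpoints of an earlier pair are at distance at most $K_{j-1}\varrho$, so this annulus does not separate them. Its core thus contains an odd number of boundary points of $A^i$, and the level is skew. This proves the claim.

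The new partner has size between $\varrho$ and $2K_j\varrho$, since it does not contain the first midpoint. So all pairs are $i$-close with $K=2K_m$. The two pairings, for $i=1,2$, split the ends into alternating cycles. One of them has an odd number of ends on each side of $y$, and this is a circuit.

\medskip\noindent\emph{Few closed levels are skew.} Let $B_k$ consist of the cells of level $k$ occupied by $Y_k$ and three further cells on each side of each. These sets are nested, and $|B_k|\le7mb^{-k}$. Let $d$ be a large integer. Take the coarsest partition into cells in which every $B_k$ is a union of pieces of level at least $k+d$. Then $E+N\le C(m,b,d)\,n$, and all pieces of level at least $k+d$ lie in $B_k$.

Let $k$ be closed and skew, say with the left side of the annulus in $A^i$. This side is covered by $7mb^d$ cells of level $k+d$. One of them, $R$, contains the left sides of $q$ consecutive concentric annuli of ratio $5M^2$ inside the given one, where $q\to\infty$ as $L\to\infty$. The next cell $R'$ of level $k+d$ lies in $B_k$ and in all their cores. Let $z$ be the right endpoint of $\psi_i(R')$, and let $l$ be the integer with $2b^{-k-d}\le e^{-l}<2e\,b^{-k-d}$.

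None of the $q$ annuli is a neck of level $k$. Otherwise its left side would lie in $A_k$ by (R1), and then so would its right side by (R2). Hence all their right sides have length larger than $b^{-k-1}$, and at most $Cmb$ of them meet $B_k$. Discard these annuli, their neighbors, and the first and last annulus.

The image of each remaining right side is covered by $O(\log M)$ arcs $[z+r,z+2r]$ with $r\in2^{\mathbb Z}$. If $d$ is large in terms of $M$ and $H$, one of these arcs has mass at least $e^{H-l}$. For this $r$, the arc $[z-r,z]$ contains $\psi_i(R')$ and lies in $\psi_i(R\cup R')$, while $[z+r/2,z+4r]$ avoids $\psi_i(B_k)$. So $r$ is an $l$-branch. Each $r$ arises at most twice, and we get $F(l)\ge q/2-Cmb$.

Different levels $k$ give different integers $l$. By (T3), at most $C(m,b,d)\,n/(q/2-Cmb)$ closed levels are skew. This is at most $n/2m$ for large $L$.
\end{proof}

The cells adjacent to $A_k$ lie outside $A_k$ and inside $A_{k-1}$. So the circuits of different levels have disjoint cells. Therefore property (C) holds as soon as
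\begin{equation}\label{e:closed}
\text{for all large $n$ and every initial cell, at least $n/m$ levels are closed.}
\end{equation}

\section{Putting it all together}\label{s:together}

\begin{proof}[Proof of Theorem \ref{t:det}(a)]
Choose $\beta_1+\beta_2<\beta<2$ and $m\ge100/(2-\beta)$. By Lemma \ref{l:width} with $I=\{1,2\}$, at most $14n/100$ levels have $r_k\ge m/2$. By \eqref{e:few} and \eqref{e:wide}, at least $n/2$ levels are closed for large $n$. This gives \eqref{e:closed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:det}(b)]
Fix $m$. Let $\mathcal E_n$ be the set of $\theta$ for which, for the pair $(\psi_1,\psi_2(\cdot+\theta))$ and some initial cell of level $n$, fewer than $n/m$ levels are closed. We show that, for suitable $b$ and $M$,
\begin{equation}\label{e:cover}
\mathcal E_n\text{ is covered by $O(b^{130n/m})$ cells of level $n$.}
\end{equation}
Then $\limsup\mathcal E_n$ has dimension at most $130/m$, and \eqref{e:closed} holds outside this set. Since $m$ is arbitrary, the theorem follows.

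Fix $\theta\in\mathcal E_n$ and such an exploration. By \eqref{e:few} and \eqref{e:wide}, all but $3n/m$ levels have $r_k\ge m/2$. Call $k$ \emph{$i$-pure} if the components of $A_k$ are connected by $i$-links alone. Put $Y'_k=Y_{k^*}$, where $k^*$ is the least $i$-pure level with $k^*\ge k$, and put $Y_k'=\{y\}$ if there is none. Lemma \ref{l:width} applies to these sets with $I=\{i\}$ and $\beta=3/2$. So at most $28n/m$ levels are $i$-pure with $r_k\ge m/2$.

Hence all but $59n/m$ levels are neither $1$-pure nor $2$-pure. Call these levels \emph{mixed}. At a mixed level, some component of $A_k$ contains both a side of a $1$-neck and a side of a $2$-neck of level $k$.

Let $O_k$ be the union of the cells of level $k$ occupied by $Y_k$, and let $\theta_k$ be $\theta$ rounded down to a multiple of $b^{-k}$. Let $\mathcal N_i^k$ be the union of the sides of the $i$-necks of level $k$ for the unrotated map $\psi_i$. Define two lists of cells of level $k$:
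\begin{itemize}
\item $\mathcal L_1$: those that meet $\mathcal N_1^k$ and are within distance $2b^{1-k}$ of $O_{k-1}$;
\item $\mathcal L_2$: those that meet $\mathcal N_2^k$ and are within distance $2b^{1-k}$ of $O_{k-1}+\theta_{k-1}$.
\end{itemize}
Both lists are determined by $(O_{k-1},\theta_{k-1})$. Call $k$ \emph{congested} if one of them has more than $30m$ members.

At a congested level there is a defect of level $k$ within distance $5b^{1-k}$ of $Y_{k-1}$ and at distance at least $10b^{-k}$ from $Y_k$. Choose one for each congested level. These defects have disjoint supports, and $T\le12m(n+1)$. By Lemma \ref{l:defects}, for large $M$ and $n$ at most $n/m^2$ levels are congested.

We count the possible values of $(O_k,\theta_k)$ given $(O_{k-1},\theta_{k-1})$. Write $C(m)$ for constants depending only on $m$.
\begin{itemize}
\item There are always at most $b^{2m+1}$ values.
\item If $k$ is not congested, there are at most $C(m)b^2$. Indeed $\theta_k$ has $b$ values. If $r_k=1$, then $O_k$ has at most $C(m)b$ values. If $r_k\ge2$, each component of $A_k$ contains a side of a neck. Then $O_k$ lies within $C(m)$ cells of $\mathcal L_1\cup(\mathcal L_2-\theta_k)$ and has at most $C(m)$ values.
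\item If $k$ is mixed and not congested, there are at most $C(m)$, since $\theta_k$ is then within $C(m)b^{-k}$ of the difference set $\mathcal L_2-\mathcal L_1$.
\end{itemize}
There are at most $3^n$ ways to assign these cases to the levels. So $\theta_n$ takes at most
\[
O(1)\,(3C(m))^n\,b^{118n/m}\,b^{(2m+1)n/m^2}
\]
values. For large $b$ this proves \eqref{e:cover}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
The image of Lebesgue measure under $h_i^{-1}(\cdot+\theta)$ is $\nu_i$, whatever $\theta$ is. If $\gamma_1\gamma_2<2$, one of the measures is subcritical, and Theorem \ref{t:tame} allows $\beta_1+\beta_2<2$. If both are critical, we may take $\beta_1=\beta_2=5/4$. Theorems \ref{t:det} and \ref{t:criterion} give (a) and the first statement of (b).

Suppose now that the measures are independent. By \eqref{e:light}, Lemma \ref{l:xi} and the Borel--Cantelli lemma, $\nu_2(Q)\ge|Q|^C$ for all small dyadic $Q$. So $h_2^{-1}$ is H\"older and maps sets of dimension zero to null sets. Hence, almost surely, property (C) holds at $\theta=h_2(u)$ for almost every $u\in\T$. This is the same as property (C) at $\theta=0$ for the measures $\nu_1$ and $\nu_2(\cdot+u)$. That pair has the law of $(\nu_1,\nu_2)$, so Fubini's theorem completes the proof.
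\end{proof}

\begin{proof}[Proof of Theorem \ref{t:one}]
Apply Theorem \ref{t:two}(a) with $\gamma_1=0$, $\gamma_2=\sqrt2$ and $\theta=0$. On $\T$ we have $f_+=\eta$ and $f_-=\eta\circ h$. So $f_+$ is H\"older on $\T$, and hence in $\D$.

Let $I$ be a short arc. Apply (T1) to the partition into $I$ and a fixed large number of arcs of equal mass. This gives $\log\log\frac1{|I|}\le C\log\frac1{\nu(I)}+O(1)$. Thus $\nu(I)=O((\log\frac1{|I|})^{-1/C})$, which yields the modulus of continuity of $f_-$.
\end{proof}

\begin{thebibliography}{BKNSW15}

\bibitem[AS14]{AS14} A\"id\'ekon, E., Shi, Z. \textit{The Seneta--Heyde scaling for the branching random walk.} Ann. Probab. {\bf 42}, 2014.

\bibitem[AJKS11]{AJKS11} Astala, K., Jones, P., Kupiainen, A., Saksman, E. \textit{Random conformal weldings.} Acta Math. {\bf 207}, 2011.

\bibitem[BKNSW15]{BKNSW15} Barral, J., Kupiainen, A., Nikula, M., Saksman, E., Webb, C. \textit{Basic properties of critical lognormal multiplicative chaos.} Ann. Probab. {\bf 43}, 2015.

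\bibitem[BK23]{BK23} Binder, I., Kojar, T. \textit{Inverse of the Gaussian multiplicative chaos: Lehto welding of independent quantum disks.} arXiv:2311.18163.

\bibitem[DRSV14]{DRSV14} Duplantier, B., Rhodes, R., Sheffield, S., Vargas, V. \textit{Renormalization of critical Gaussian multiplicative chaos and KPZ relation.} Comm. Math. Phys. {\bf 330}, 2014; arXiv:1212.0529.

\bibitem[HP21]{HP21} Holden, N., Powell, E. \textit{Conformal welding for critical Liouville quantum gravity.} Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 57}, 2021.

\bibitem[JS00]{JS00} Jones, P., Smirnov, S. \textit{Removability theorems for Sobolev functions and quasiconformal maps.} Ark. Mat. {\bf 38}, 2000.

\bibitem[JuS17]{JuS17} Junnila, J., Saksman, E. \textit{Uniqueness of critical Gaussian chaos.} Electron. J. Probab. {\bf 22}, 2017; arXiv:1506.05099.

\bibitem[K85]{K85} Kahane, J.-P. \textit{Sur le chaos multiplicatif.} Ann. Sci. Math. Qu\'ebec {\bf 9}, 1985.

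\bibitem[KaMS22]{KaMS22} Kavvadias, K., Miller, J., Schoug, L. \textit{Conformal removability of $SLE_4$.} arXiv:2209.10532.

\bibitem[KuMS23]{KuMS23} Kupiainen, A., McAuley, M., Saksman, E. \textit{Conformal welding of independent Gaussian multiplicative chaos measures.} arXiv:2305.18062.

\bibitem[LV73]{LV73} Lehto, O., Virtanen, K. I. \textit{Quasiconformal mappings in the plane.} Springer, 1973.

\bibitem[LR18]{LR18} Lin, P., Rohde, S. \textit{Conformal welding of dendrites.} Preprint, 2018.

\bibitem[N24]{N24} Ntalampekos, D. \textit{Metric definition of quasiconformality and exceptional sets.} Math. Ann. {\bf 389}, 2024.

\bibitem[O61]{O61} Oikawa, K. \textit{Welding of polygons and the type of Riemann surfaces.} Kodai Math. Sem. Rep. {\bf 13}, 1961.

\bibitem[RV14]{RV14} Rhodes, R., Vargas, V. \textit{Gaussian multiplicative chaos and applications: a review.} Probab. Surveys {\bf 11}, 2014.

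\bibitem[S16]{S16} Sheffield, S. \textit{Conformal weldings of random surfaces: SLE and the quantum gravity zipper.} Ann. Probab. {\bf 44}, 2016.

\bibitem[T12]{T12} Tecu, N. \textit{Random conformal weldings at criticality.} arXiv:1205.3189.

\end{thebibliography}
\end{document}
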